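\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fU}{\mathfrak{U}}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
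\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title[Quasi-Projective Moduli over $\bZ$]{Quasi-Projective Moduli over $\bZ$ for Polarized klt Minimal Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that bounded moduli problems of polarized klt pairs with nef log canonical divisor are separated and have quasi-projective coarse moduli spaces over any Noetherian ring, in particular over $\bZ$. In positive characteristic and dimension at least four, each pair is required to have a log resolution or to be strongly $F$-regular. The moduli space is neither normalized nor reduced, so the result also removes the normalization from Jiang's theorem in characteristic zero. The proof replaces weak positivity by an inequality for Wronskians that holds in every characteristic.
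\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless stated otherwise, $k$ is an algebraically closed field of arbitrary characteristic, and schemes and stacks are defined over $\bZ$. We write $\bN=\{1,2,\dots\}$.
\vspace*{12pt}

Moduli spaces of polarized varieties usually appear first as algebraic spaces. Even when they are separated, they need not be quasi-projective \cite{Kol06}. In characteristic zero, Viehweg proved quasi-projectivity for polarized manifolds with semiample canonical bundle \cite{Vie95}.

For klt singularities, again in characteristic zero, Jiang constructed the moduli space $G_{klt}(d,u,\sigma)$ of polarized good minimal models \cite{Jia23}. The main theorem of \cite{Jia26} says that its normalization is quasi-projective, and that the space itself is quasi-projective if its non-normal locus is proper. In Kodaira dimension one, Hattori proved quasi-projectivity after seminormalization \cite{Hat26}. On jet-stable loci, Birkar constructed quasi-finite morphisms to projective moduli spaces \cite{Bir26}.

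These results rest on the Hodge-theoretic positivity of direct images, which is not available in positive or mixed characteristic. In that setting quasi-projectivity is known for classes such as curves, abelian varieties and K3 surfaces \cite{MFK94,MP15}, and there are projectivity theorems for proper moduli spaces of $F$-pure stable varieties \cite{Pat14}. Asymptotic Chow stability cannot treat klt varieties. It forces all multiplicities in dimension $n$ to be at most $(n+1)!$ \cite{Mum77}, whereas klt surface singularities already have unbounded multiplicity.

We extend the main theorem of \cite{Jia26} to positive and mixed characteristic. We also remove the normalization, allow a boundary, and weaken semiampleness to nefness. Let $\fP=\fP(n,c)$ be the stack over $\bZ$ of polarized pairs $(X,B,L)$, where $X$ is a normal projective variety of dimension $n$, the divisor $c(K_X+B)$ is Cartier, and $L$ is an ample line bundle (Definition~\ref{def:stack}).

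\begin{thm}[= Theorem \ref{thm:main'}]\label{thm:main}
Let $\Bbbk$ be a Noetherian ring, and let $\fM\subset\fP\otimes\Bbbk$ be a locally closed substack of finite type over $\Bbbk$. Assume that for every geometric point $(X,B,L)$ of $\fM$:
\begin{itemize}
\item $(X,B)$ is klt and $K_X+B$ is nef, and
\item if $n\geq4$ and the characteristic is positive, then $(X,B)$ has a log resolution or is strongly $F$-regular.
\end{itemize}
Then $\fM$ has finite diagonal, and its coarse moduli space is a quasi-projective scheme over $\Bbbk$.
\end{thm}

No prime is excluded, the index $c$ may be divisible by the characteristic, and $\fM$ may be non-reduced. Separatedness is part of the conclusion. Theorem~\ref{thm:open} gives the ample line bundle, and shows that $\fM$ maps to an open substack of $\fP$ whose coarse moduli space is quasi-projective over $\bZ$. In characteristic zero we obtain the following.

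\begin{cor}[= Corollary \ref{cor:jiang'}]
The moduli space $G_{klt}(d,u,\sigma)$ of \cite{Jia23,Jia26} is a quasi-projective scheme.
\end{cor}

The next theorem takes the place of weak positivity. A weight on a graded ring is the order function of a multiplicative filtration, and $\widehat w(\sigma)=\lim_\ell w(\sigma^\ell)/\ell$. The condition ``valuatively lc'' is defined in \S\ref{sec:sing}. It agrees with ``lc'' whenever a log resolution exists.

\begin{thm}[= Theorem \ref{thm:key'} with $\tau=0$]\label{thm:key}
Let $(X,\Delta)$ be a projective valuatively lc pair with $q(K_X+\Delta)$ Cartier. Let $w$ be a weight on $\bigoplus_mH^0(X,mq(K_X+\Delta))$ such that the weight of each Wronskian is at least the sum of the weights of its arguments. Then there is a reduced divisor $F$ on $X$ such that $\widehat w(\sigma)\geq0$ for every section $\sigma$ vanishing on $F$.
\end{thm}

\noindent\textbf{Sketch of the proofs.}
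The Wronskian of the sections $\sigma x^\alpha$, where $\alpha$ runs over a lattice simplex centered at $0$, is a product of powers of $\sigma$ and of $d\log x_1\wedge\dots\wedge d\log x_n$. The weight of $\sigma x^\alpha$ is asymptotically concave in $\alpha$. At a point of differentiability, averaging over a small simplex therefore loses nothing to first order. Log canonicity says that $\sigma$ is integral over the ring generated by such logarithmic forms, and Theorem~\ref{thm:key} follows.

Products and Wronskians are defined in families over $\bZ$. The linear relations among all iterated products and Wronskians of a fixed degree give a point of a Grassmannian, which refines the Hilbert point. Theorem~\ref{thm:key} implies that this point is stable, and Seshadri's geometric invariant theory over $\bZ$ then gives Theorem~\ref{thm:main}. The argument uses no Hodge theory, no Kodaira-type vanishing and no minimal model program.

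Several ideas come from earlier work. The use of Wronskians to prove positivity goes back to Arakelov \cite{Ara71}, and jet determinants are the main tool of \cite{Bir26}. Absorbing a small multiple of the polarization into the boundary is the method of Esnault and Viehweg \cite{EV91,Vie95}, also used in \cite{Jia26}. Our valuative condition is modeled on Temkin's K\"ahler seminorm \cite{Tem16}. The concave function in \S\ref{sec:positivity} is a Chebyshev transform in the sense of \cite{WN14}.

\section{Preliminaries}

\subsection{Pairs and singularities}\label{sec:sing}

A \emph{pair} $(X,\Delta)$ is a normal variety $X$ over $k$ of dimension $n\geq1$ with an effective $\bQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\bQ$-Cartier. If $q(K_X+\Delta)$ is Cartier, we regard its sections as rational $q$-canonical forms $\sigma$ with $\dv\sigma+q\Delta\geq0$. The latter divisor is the \emph{zero divisor} of $\sigma$.

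Valuations of $k(X)$ are trivial on $k$ and may have any rank. A \emph{logarithmic form} is a nonzero rational form
\[
\eta=d\log x_1\wedge\dots\wedge d\log x_n,\qquad x_i\in k(X)^*.
\]

\begin{defn}
The pair $(X,\Delta)$ is \emph{valuatively lc} if for every valuation $v$ of $k(X)$ with a center on $X$ there is a logarithmic form $\eta$ such that
\[
v(\omega/\eta^q)\geq0,
\]
where $\omega$ generates $\cO_X(q(K_X+\Delta))$ at the center of $v$. It is \emph{valuatively klt} if for every effective Cartier divisor $D$ there is a rational $t>0$ such that $(X,\Delta+tD)$ is valuatively lc.
\end{defn}

The definition does not depend on $q$, and it is preserved when $t$ is decreased. Logarithmic forms have at most simple poles along every divisor over $X$, so valuatively lc pairs are lc.

\begin{lemma}\label{lem:unit}
Let $A$ be a subring of a field $K$, and let $(z_i)$ be a family of elements of $K^*$. The following are equivalent.
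\begin{enumerate}
\item Every valuation $v$ of $K$ that is non-negative on $A$ has $v(z_i)\leq0$ for some $i$.
\item There is a polynomial $P$ over $A$ without constant term such that $P(z)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (2) implies (1). If (2) fails, the $z_i$ lie in a maximal ideal of $A[z]$. A valuation ring dominating the corresponding local ring violates (1).
\end{proof}

Cover $X$ by finitely many affine open sets $\Spec A$ on which $q(K_X+\Delta)$ has a generator $\omega$. By the lemma, $(X,\Delta)$ is valuatively lc if and only if on each of them there is an identity
\begin{equation}\label{eq:certificate}
P(\eta_1^q/\omega,\dots,\eta_s^q/\omega)=1,
\end{equation}
where the $\eta_i$ are logarithmic forms and $P$ is a polynomial over $A$ without constant term. In particular, finitely many logarithmic forms suffice for all valuations.

\begin{prop}\label{prop:sing}
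A pair $(X,B)$ is valuatively klt in each of the following cases:
\begin{enumerate}
\item $\operatorname{char}k=p>0$ and $(X,B)$ is strongly $F$-regular;
\item $(X,B)$ is klt and has a log resolution.
\end{enumerate}
\end{prop}

\begin{proof}
(1). We refer to \cite{HW02,SS10} for the standard properties of strongly $F$-regular pairs. The pair $(X,\Delta)$ with $\Delta=B+tD$ is strongly $F$-regular for small $t>0$, so it suffices to show that such a pair is valuatively lc. We may assume that $X=\Spec A$ and that $\omega$ generates $\cO_X(q(K_X+\Delta))$. Fix a valuation $v$ that is non-negative on $A$, and put
\[
a(\eta)=\tfrac1q\,v(\eta^q/\omega).
\]
Suppose that $a(\eta)>0$ for every logarithmic form $\eta$. Choose one such form $\eta_0$, and let $b\in A$ be a numerator of $\eta_0^q/\omega$. Then $v(b)\geq a(\eta_0)$.

By strong $F$-regularity, there are $e\geq1$ and an $A$-linear map
\[
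\psi:F^e_*A(\lceil(p^e-1)\Delta\rceil)\to A,\qquad \psi(b)=1.
\]
Let $C$ be the Cartier operator. By duality, there is a rational section $\theta$ of $\omega_X^{1-p^e}$ with $\dv\theta\geq(p^e-1)\Delta$ such that
\[
\psi(f)\,\eta=C^e(f\theta\eta^{p^e})
\]
for all $f\in A$ and all rational $n$-forms $\eta$. Note that $\theta^q\omega^{p^e-1}\in A$.

Let $\eta=d\log x_1\wedge\dots\wedge d\log x_n$ be any logarithmic form. Put $g_0=b\,\theta\eta^{p^e-1}\in k(X)$, and define $g_1,\dots,g_e$ by $C(g_l\eta)=g_{l+1}\eta$. Then
\[
g_e=1,\qquad v(g_0)\geq v(b)+(p^e-1)a(\eta)>v(b)\geq0.
\]
The $x_i$ form a $p$-basis of $k(X)$. With $\partial_i=x_i\,\partial/\partial x_i$, the usual formula for $C$ reads
\[
g_{l+1}^p=\prod_{i=1}^n(1-\partial_i^{p-1})\,g_l.
\]
Let $\gamma$ be the maximum of $0$ and the values $-v(\partial_if/f)$, where $f$ runs over the nonzero elements $\partial^\alpha g_l$. There are finitely many of these, since $\partial_i^p=\partial_i$. Then
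\[
p\,v(g_{l+1})\geq v(g_l)-n(p-1)\gamma.
\]
Multiplying by $p^l$ and summing over $0\leq l<e$ gives $n(p^e-1)\gamma\geq v(g_0)>v(b)$.

In particular $\gamma>0$, so $\gamma=-v(\partial_if/f)$ for some $i$ and $f$. Replacing $x_i$ by $f$ gives a logarithmic form $\eta'=(\partial_if/f)\eta$ with
\[
a(\eta')=a(\eta)-\gamma<a(\eta)-\frac{v(b)}{n(p^e-1)}.
\]
Start from $\eta_0$ and repeat this $n(p^e-1)$ times. We reach a logarithmic form with $a<0$, a contradiction.

(2). In characteristic zero, take a log resolution $Y$ of $(X,B+D)$ and choose $t>0$ with $(X,B+tD)$ lc. Near the center of $v$ on $Y$, choose coordinates $x_1,\dots,x_n$ such that the crepant pullback of $B+tD$ is supported on $x_1\cdots x_n=0$. Its coefficients are at most $1$, so $d\log x_1\wedge\dots\wedge d\log x_n$ has the required property.

In positive characteristic, let $\pi:Y\to X$ be a log resolution of $(X,B)$, and let $B_Y^+$ be the positive part of the crepant pullback of $B$. The pair $(Y,B_Y^+)$ is snc with coefficients less than $1$, hence strongly $F$-regular. By (1), $(Y,B_Y^++t\pi^*D)$ is valuatively lc for small $t>0$. A local generator for $(X,B+tD)$ pulls back to a regular multiple of a local generator for this pair, so $(X,B+tD)$ is valuatively lc.
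\end{proof}

\subsection{Families of polarized pairs}

Fix $n,c\in\bN$. We record the boundary by a homomorphism of sheaves, following the device of Koll\'ar used in \cite{KP17}.

\begin{defn}\label{def:stack}
An object of $\fP=\fP(n,c)$ over a scheme $S$ consists of
\begin{enumerate}
\item a flat proper morphism $f:X\to S$ of finite presentation whose geometric fibers are normal varieties of dimension $n$,
\item a line bundle $\cK$ on $X$ and a homomorphism $\varphi:(\Omega^n_{X/S})^{\otimes c}\to\cK$ that is nonzero on every fiber, and
\item a relatively ample class $L\in\Pic_{X/S}(S)$.
\end{enumerate}
\end{defn}

On the smooth locus of a geometric fiber $X_s$, the map $\varphi$ vanishes along a divisor. We write its closure as $cB_s$, so that $\cK_s=\cO_{X_s}(c(K_{X_s}+B_s))$. Conversely, a polarized locally stable family with normal connected fibers and with $c(K_{X/S}+B)$ Cartier gives an object of $\fP$.

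By the representability of the Hilbert, Picard and Hom functors, $\fP$ is an algebraic stack locally of finite type over $\bZ$. Its diagonal is separated and of finite type. Its stabilizers are affine, because they preserve an ample class.

\begin{lemma}\label{lem:threshold}
Let $S\to\fP$ be a family over a Noetherian scheme whose geometric fibers are valuatively klt. Let $H$ be a power of $L$ with no higher cohomology on the fibers. Then there is $t_0>0$ such that $(X_s,B_s+tD)$ is valuatively lc for all geometric points $s$, all $D\in|H_s|$, and all rational $0\leq t\leq t_0$.
\end{lemma}

\begin{proof}
After an \'etale cover of $S$, the couples $(s,D)$ are parametrized by a projective bundle over $S$. Let $Z$ be an integral closed subscheme of this bundle. At the geometric generic point of $Z$ we have identities \eqref{eq:certificate} for some $t>0$.

They involve finitely many data, so they are defined over an integral scheme $Z'$ that is dominant and of finite type over $Z$. After shrinking $Z'$, the affine open sets cover every fiber, the forms $\omega$ restrict to generators, and the $\eta_i$ restrict to logarithmic forms. Thus the same $t$ works on a dense open subset of $Z$. We conclude by Noetherian induction.
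\end{proof}

\subsection{Wronskians}

For $j\in\bN$ put
\[
I_j=\{\alpha\in\bZ_{\geq0}^n:\ |\alpha|\leq(n+1)j\},\qquad \nu(j)=\#I_j.
\]
The barycenter of $I_j$ is $j\mathbf 1=(j,\dots,j)$.

Let $X\to S$ be smooth of relative dimension $n$, and let $M$ be a line bundle on $X$. The sheaf of relative principal parts of $M$ of order $(n+1)j$ is locally free of rank $\nu=\nu(j)$. Its graded pieces are the sheaves $\operatorname{Sym}^i\Omega_{X/S}\otimes M$, so its determinant is $M^\nu\otimes\omega_{X/S}^{\nu j}$. The determinant of the principal parts of sections $u_1,\dots,u_\nu$ of $M$ is their \emph{Wronskian}
\[
\Wr_j(u_1,\dots,u_\nu)\in H^0(X,M^\nu\otimes\omega_{X/S}^{\nu j}).
\]
It is $\cO_S$-multilinear and commutes with base change. In \'etale coordinates it equals $\det(\partial^{[\alpha]}u_l)\,(dx_1\wedge\dots\wedge dx_n)^{\nu j}$, where the $\partial^{[\alpha]}$, $\alpha\in I_j$, are the Hasse derivatives.

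\begin{lemma}\label{lem:wronskian}
Let $X$ be a variety over $k$, let $\sigma$ be a rational section of $M$, and let $\eta=d\log x_1\wedge\dots\wedge d\log x_n$ be a logarithmic form. Then
\[
\Wr_j\bigl((\sigma x^{\alpha-j\mathbf 1})_{\alpha\in I_j}\bigr)=\pm(\sigma\eta^j)^{\nu(j)}.
\]
\end{lemma}

\begin{proof}
The $x_i$ are \'etale coordinates on a dense open set. The matrix $(\partial^{[\alpha]}x^\beta)$ is unitriangular, so the Wronskian of the monomials $x^\alpha$ is $\pm(dx_1\wedge\dots\wedge dx_n)^{\nu j}$. By the Leibniz rule, a common factor of the arguments comes out to the power $\nu$. Apply this to the factor $\sigma x^{-j\mathbf 1}$.
\end{proof}

\subsection{Weights on graded rings}

\begin{defn}
Let $R=\bigoplus_{m\geq0}R_m$ be a graded domain with $R_0=k$. A \emph{weight} on $R$ is a function $w$ on homogeneous elements, with $w(0)=\infty$, such that
\begin{enumerate}
\item $w(\sigma+\sigma')\geq\min\{w(\sigma),w(\sigma')\}$ for $\sigma,\sigma'$ of the same degree,
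\item $w(\sigma\sigma')\geq w(\sigma)+w(\sigma')$, and
\item for some constant $C$, we have $w(\sigma)\in[-Cm,Cm]$ for all nonzero $\sigma\in R_m$.
\end{enumerate}
\end{defn}

By Fekete's lemma, $\widehat w(\sigma)=\lim_\ell w(\sigma^\ell)/\ell$ exists and is at least $w(\sigma)$. For $\sigma\neq0$ and $\delta>0$ there is a constant $C'$ with
\begin{equation}\label{eq:fekete}
w(\sigma^\ell)\geq\ell(\widehat w(\sigma)-\delta)-C'\qquad\text{for all }\ell\geq0.
\end{equation}
Together with the binomial formula, this shows that $\widehat w$ is again a weight. It satisfies $\widehat w(\sigma^\ell)=\ell\,\widehat w(\sigma)$.

\subsection{Geometric invariant theory over \texorpdfstring{$\bZ$}{Z}}

Let $G=\PGL_r\times\GL_\rho$ act linearly on a projective space over $\bZ$, and let $Y$ be an invariant closed subscheme. By the Hilbert--Mumford criterion \cite[Theorem 2.1]{MFK94}, a geometric point $y$ of $Y$ is \emph{stable} if and only if, for every nontrivial one-parameter subgroup, some homogeneous coordinate of positive weight is nonzero at $y$.

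\begin{thm}[{\cite[Part II]{Ses77}}]\label{thm:seshadri}
The stable points form an open subscheme $Y^s\subset Y$. There is a $G$-invariant morphism $Y^s\to Q$ to a projective $\bZ$-scheme whose nonempty geometric fibers are single orbits. Some power of $\cO(1)$ is equivariantly the pullback of an ample line bundle on $Q$.
\end{thm}

We also recall why the action on $Y^s$ is proper.

\begin{lemma}\label{lem:proper}
Let $O$ be a discrete valuation ring with fraction field $K$. If $y,y'\in Y^s(O)$ and $y'=gy$ with $g\in G(K)$, then $g\in G(O)$.
\end{lemma}

\begin{proof}
By the elementary divisor theorem we may assume that $g=\lambda(\pi)$, where $\pi$ is a uniformizer and $\lambda$ is a diagonal one-parameter subgroup. Take primitive coordinate vectors in a basis of weight vectors, with weights $a_i$. After rescaling by a unit, $y_i'=\pi^{a_i-a}y_i$ for some integer $a$.

Suppose that $\lambda$ is nontrivial. Since the reduction of $y$ is stable, some $y_i$ with $a_i<0$ is a unit, so $a<0$. Since the reduction of $y'$ is stable, some $y_i'$ with $a_i>0$ is a unit, so $a>0$. This is a contradiction.
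\end{proof}

\section{Positivity of Weights on Log Canonical Rings}\label{sec:positivity}

Let $(X,\Delta)$ be a projective pair with $q(K_X+\Delta)$ Cartier, and put
\[
R=\bigoplus_{m\geq0}R_m,\qquad R_m=H^0(X,mq(K_X+\Delta)).
\]
Let $a,i\in\bN$ and $\nu=\nu(qi)$. Since $X$ is normal and $\Delta\geq0$, the Wronskian on the smooth locus defines a map
\[
\Wr_{qi}:R_a^{\otimes\nu}\to R_{\nu(a+i)}.
\]

\begin{thm}\label{thm:key'}
Assume that $(X,\Delta)$ is valuatively lc. Let $w$ be a weight on $R$, and let $\tau\in\bR$ be such that
\begin{equation}\label{eq:compatible}
w\bigl(\Wr_{qi}(u_1,\dots,u_\nu)\bigr)\geq w(u_1)+\dots+w(u_\nu)+i\nu\tau
\end{equation}
for all $a,i\in\bN$ and $u_1,\dots,u_\nu\in R_a$. Then there is a reduced divisor $F$ on $X$ such that $\widehat w(\sigma)\geq m\tau$ for every $\sigma\in R_m$ whose zero divisor contains $F$.
\end{thm}

\begin{proof}
Subtracting $m\tau$ from $w$ on each $R_m$, we may assume that $\tau=0$. By \eqref{eq:certificate} there are logarithmic forms
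\[
\eta_h=d\log x_{h1}\wedge\dots\wedge d\log x_{hn},\qquad h=1,\dots,s,
\]
with the following property. For every valuation $v$ of $k(X)$ there is an $h$ such that
\begin{equation}\label{eq:dominated}
v(u/\eta_h^{aq})\geq0\qquad\text{for all }a\in\bN\text{ and }u\in R_a.
\end{equation}
Let $F$ be the union of the zeros and poles of all the $x_{hl}$. Fix $m\geq1$ and a nonzero $\sigma\in R_m$ vanishing on $F$.

\smallskip
\textit{Step 1.} We attach a concave function to $\sigma$.

For $\gamma\in\bZ^{sn}$ write $x^\gamma=\prod x_{hl}^{\gamma_{hl}}$. Since $\sigma$ vanishes on $F$, there is a rational cube $\Pi\subset\bR^{sn}$ centered at $0$ such that $\sigma^\ell x^\gamma\in R_{\ell m}$ for all integers $\ell\geq0$ and all $\gamma\in\ell\Pi\cap\bZ^{sn}$. For rational $\beta\in\Pi$ put
\[
g(\beta)=\tfrac1\ell\,\widehat w(\sigma^\ell x^{\ell\beta}),
\]
where $\ell$ is any common denominator of $\beta$. This function is bounded, and it is concave because $\widehat w$ is a weight. Hence it extends to a continuous concave function on the interior of $\Pi$. We must show that $g(0)\geq0$.

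We claim that, as $\ell\to\infty$,
\begin{equation}\label{eq:uniform}
w(\sigma^\ell x^\gamma)\geq\ell\,g(\gamma/\ell)-o(\ell)\qquad\text{uniformly for }\gamma/\ell\in\tfrac12\Pi.
\end{equation}
Given $\delta>0$, divide $\frac12\Pi$ into finitely many rational cubes on each of which $g$ varies by at most $\delta$. Choose $\ell_0$ such that, at every vertex $\beta$, the vector $\ell_0\beta$ is integral and $w(\sigma^{\ell_0}x^{\ell_0\beta})\geq\ell_0(g(\beta)-\delta)$.

Write $(\ell,\gamma)$ as a non-negative real combination of the vectors $(\ell_0,\ell_0\beta)$, where $\beta$ runs over the vertices of a cube containing $\gamma/\ell$. Round the coefficients down. The remainder is an integral vector $(\ell',\gamma')$ with $\gamma'\in\ell'\Pi$ and $\ell'\leq2^{sn}\ell_0$. This factors $\sigma^\ell x^\gamma$ in $R$ and gives
\[
w(\sigma^\ell x^\gamma)\geq\ell\bigl(g(\gamma/\ell)-2\delta\bigr)-O(1),
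\]
which proves the claim.

\smallskip
\textit{Step 2.} We apply \eqref{eq:compatible} to the monomials $\sigma^\ell x^\gamma$.

Let $\Sigma_h$ be the simplex $\{y_l\geq-1,\ \sum_ly_l\leq1\}$ in the $h$-th summand $\bR^n$ of $\bR^{sn}$, and let $dy$ be its Lebesgue probability measure. Its barycenter is $0$. Fix a rational $\beta\in\frac14\Pi$ and a rational $\epsilon>0$ with $\epsilon\Sigma_h\subset\frac14\Pi$ for all $h$.

Take $\ell$ so divisible that $\ell\beta$ is integral and $j=\ell\epsilon$ is a multiple of $q$. With $x_h=(x_{h1},\dots,x_{hn})$, the sections
\[
u_\alpha=\sigma^\ell x^{\ell\beta}x_h^{\alpha-j\mathbf 1},\qquad\alpha\in I_j,
\]
belong to $R_{\ell m}$. By Lemma~\ref{lem:wronskian}, their Wronskian is $\pm(\sigma x^\beta\eta_h^\epsilon)^{\ell\nu(j)}$. So sufficiently divisible powers of the formal expression $\sigma x^\beta\eta_h^\epsilon$ lie in $R$, and we define $\widehat w$ of this expression by homogeneity. By \eqref{eq:compatible} and \eqref{eq:uniform},
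\[
\widehat w(\sigma x^\beta\eta_h^\epsilon)\geq\frac1{\nu(j)}\sum_{\alpha\in I_j}g\Bigl(\beta+\epsilon\,\frac{\alpha-j\mathbf 1}{j}\Bigr)-o(1),
\]
where $(\alpha-j\mathbf 1)/j$ is viewed as a point of $\Sigma_h$. These are Riemann sums, so letting $\ell\to\infty$ gives
\begin{equation}\label{eq:average}
\widehat w(\sigma x^\beta\eta_h^\epsilon)\geq\int_{\Sigma_h}g(\beta+\epsilon y)\,dy.
\end{equation}

\smallskip
\textit{Step 3.} We use the assumption on the singularities.

For sufficiently divisible $\ell$, the sections
\[
\theta_0=(\sigma x^\beta)^{\ell(1+\frac{\epsilon}{mq})},\qquad \theta_h=(\sigma x^\beta\eta_h^\epsilon)^\ell\quad(1\leq h\leq s)
\]
lie in the same graded piece of $R$. Apply \eqref{eq:dominated} to a power of $\sigma x^\beta$. It shows that every valuation satisfies $v(\theta_h/\theta_0)\leq0$ for some $h\geq1$. Lemma~\ref{lem:unit} with $A=k$ then gives an equation
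\[
\theta_0^d=\sum_{l=1}^dP_l(\theta_1,\dots,\theta_s)\,\theta_0^{d-l},
\]
where $P_l$ is a form of degree $l$ over $k$. Applying $\widehat w$, we obtain $\widehat w(\theta_0)\geq\min_{h\geq1}\widehat w(\theta_h)$. Combined with \eqref{eq:average}, this says that
\begin{equation}\label{eq:mean}
\Bigl(1+\frac{\epsilon}{mq}\Bigr)g(\beta)\geq\min_h\int_{\Sigma_h}g(\beta+\epsilon y)\,dy.
\end{equation}
By continuity, \eqref{eq:mean} holds for all real $\beta\in\frac14\Pi$.

\smallskip
\textit{Step 4.} We let $\epsilon$ tend to $0$.

Suppose that $g$ is differentiable at $\beta\in\frac14\Pi$. Each $\Sigma_h$ has barycenter $0$, so the right-hand side of \eqref{eq:mean} is $g(\beta)+o(\epsilon)$. Hence $g(\beta)\geq0$. A concave function is differentiable on a dense set, so $\widehat w(\sigma)=g(0)\geq0$ by continuity.
\end{proof}

We will use the theorem in the following form, which involves only one degree.

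\begin{cor}\label{cor:finite}
In Theorem~\ref{thm:key'}, assume also that $K_X+\Delta$ is ample and that $R$ is generated by $R_1$. Let $\delta\in(0,1)$ be rational. Then there is an $m\in\bN$ with $\delta m\in\bN$ such that
\begin{equation}\label{eq:finite}
w\geq m(\tau-\delta)\ \text{ on }\ \sigma\cdot R_{(1-\delta)m}\qquad\text{for some nonzero }\sigma\in R_{\delta m}.
\end{equation}
If \eqref{eq:finite} holds for $m$, then it holds for every multiple of $m$.
\end{cor}

\begin{proof}
Choose $m_0$ and a nonzero $\sigma_0\in R_{\delta m_0}$ vanishing on $F$. Let $b_1,\dots,b_d$ be a basis of $\sigma_0R_{(1-\delta)m_0}$. Theorem~\ref{thm:key'} gives $\widehat w(b_l)\geq m_0\tau$.

The monomials of degree $\ell$ in the $b_l$ span $\sigma_0^\ell R_{(1-\delta)\ell m_0}$. By \eqref{eq:fekete}, their weights are at least $\ell m_0(\tau-\delta/2)-O(1)$. So $m=\ell m_0$ works for $\ell\gg0$. The last assertion follows by taking products.
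\end{proof}

\section{Ample Line Bundles on Moduli Spaces over \texorpdfstring{$\bZ$}{Z}}

We now construct the refined Hilbert point, prove that it is stable, and deduce the main theorem.

\begin{setup}\label{setup}
Let $\fP_0\subset\fP$ be a connected open substack of finite type, with universal family $f$. Choose a power $H$ of $L$ that is very ample and has no higher cohomology on all fibers. Locally, $H$ is represented by a line bundle and $\cV=f_*H$ is locally free, say of rank $r$.

Fix $l\in\bN$ and put $t=r/(cl)$. Let $\fP_1\subset\fP_0$ be the open substack on which $K_X+B+tH$ is ample. For $b\in\bN$ put $q=clb$, $e=rb$, and
\[
N=\cK^{lb}\otimes H^e\otimes f^*(\det\cV)^{-b},\qquad \cE=\cV^{\otimes e}\otimes(\det\cV)^{-b}.
\]
Both sheaves are independent of the representative of $H$. On a fiber, $N$ has class $q(K_X+B+tH)$.

Choose $b$ such that, on all fibers over $\fP_1$, the bundle $N$ is very ample, its positive powers have no higher cohomology, and its section ring is generated in degree one. For $m\geq1$, the sheaf $\cR_m=f_*N^m$ on $\fP_1$ is then locally free and commutes with base change. Its rank $h(m)$ is a polynomial of degree $n$. Put $\rho=h(1)$.
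\end{setup}

The map $\varphi$ and the evaluation of sections of $H$ give a homomorphism
\begin{equation}\label{eq:twist}
(\Omega^n_{X/S})^{\otimes q}\otimes f^*\cE\to N.
\end{equation}
Compose its $i\nu$-th tensor power with $\Wr_{qi}$, where $\nu=\nu(qi)$. This gives linear maps
\begin{equation}\label{eq:operation}
\cR_a^{\otimes\nu}\otimes\cE^{\otimes i\nu}\to\cR_{\nu(a+i)}
\end{equation}
that commute with base change. Their values are at first defined only on the smooth locus of $f$. They extend uniquely, because $f$ is flat with $S_2$ fibers and the complement has codimension at least two in each fiber.

Let $G=\PGL_r\times\GL_\rho$. A \emph{framing} is a trivialization of $\bP(\cV)$ together with a basis of $\cR_1$. The framings form a $G$-torsor over $\fP_1$. The bundles $\cR_1$ and $\cE$ are associated with the representations
\[
W=\bZ^\rho,\qquad E=(\bZ^r)^{\otimes e}\otimes(\det\bZ^r)^{-b}.
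\]
Define representations of $G$ by $C_1=W$ and, for $m\geq2$,
\[
C_m=\bigoplus_{a+a'=m}C_a\otimes C_{a'}\ \oplus\bigoplus_{\nu(qi)(a+i)=m}C_a^{\otimes\nu(qi)}\otimes E^{\otimes i\nu(qi)},
\]
where $a,a',i\in\bN$. Thus $C_m$ is a finite direct sum of tensor products of $m$ factors, each equal to $W$ or $E$.

For a framed family over $S$, multiplication and \eqref{eq:operation} recursively define a map $C_m\otimes\cO_S\to\cR_m$. It is surjective, since products alone generate $\cR_m$. Let $\Gr_m$ be the Grassmannian over $\bZ$ of quotients of $C_m$ of rank $h(m)$. We obtain a morphism
\[
\Phi_m:\fP_1\to[\Gr_m/G].
\]
We linearize the action by $\cO(2^{n+2}\rho)\otimes(\det W)^{-mh(m)}$, where $\cO(1)$ is the Pl\"ucker bundle. The pullback of this bundle to $\fP_1$ is
\[
\Lambda_m=(\det\cR_m)^{2^{n+2}\rho}\otimes(\det\cR_1)^{-mh(m)}.
\]

\begin{thm}\label{thm:stable}
Let $S\to\fP_1$ be a family over a Noetherian scheme. Assume that $(X_s,B_s+tD)$ is valuatively lc for all geometric points $s$ and all $D\in|H_s|$. Then $\Phi_m$ maps $S$ into $[\Gr_m^s/G]$ for every sufficiently divisible $m$.
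\end{thm}

\begin{proof}
Let $T\to S$ be the torsor of framings. It is a Noetherian scheme. We let the framing vary, so it suffices to test diagonal one-parameter subgroups.

Let $\lambda$ be a real cocharacter of the diagonal torus of $G$. We use the following notation:
\begin{itemize}
\item $\|\lambda\|$ is the largest absolute value of a weight of $\lambda$ on $W\oplus E$;
\item $\tau$ is the largest weight on $E$, and $\tau^+$ is the largest weight on $W\oplus E$;
\item $\bar\lambda$ is the average of the weights on $W$.
\end{itemize}
Then $\|\cdot\|$ is a norm. The weights on $E$ have average zero, so $\tau^+\geq\tau\geq0$.

For a geometric point $z$ of $T$, consider the largest weight of a Pl\"ucker coordinate that is nonzero at $\Phi_m(z)$. Let $\mu_m(z,\lambda)$ be this weight divided by $mh(m)$. By the Hilbert--Mumford criterion, it suffices to prove that
\begin{equation}\label{eq:HM}
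\mu_m(z,\lambda)-2^{-n-2}\,\bar\lambda>0\qquad\text{for all $z$ and all $\lambda$ with }\|\lambda\|=1.
\end{equation}

\smallskip
\textit{Step 1.} We attach a weight to $z$ and $\lambda$.

Let $(X,B,L)$ be the fiber at $z$, and put $R_m=H^0(X,N^m)$. For $u\in R_m$ with $m\geq1$, let $w(u)$ be the largest $a$ such that $u$ lies in the image of the span of the weight vectors of weight at least $a$ in $C_m\otimes k$. By the construction of $C_m$, this defines a weight on $R=\bigoplus R_m$, and $|w|\leq m\|\lambda\|$ on $R_m\setminus\{0\}$.

List the $h(m)$ jumps of the filtration defined by $w$ on $R_m$, with multiplicities. Choosing a basis of $R_m$ among the images of weight vectors, in order of decreasing weight, shows that the sum of the jumps is $mh(m)\mu_m(z,\lambda)$.

There is a coordinate vector $x\in k^r$ such that $x^{\otimes e}\in E\otimes k$ has weight $\tau$. Let $D\in|H|$ be its divisor, and put $\Delta=B+tD$. Inserting $x^{\otimes e}$ into \eqref{eq:twist} gives a map with zero divisor $qB+eD=q\Delta$. It identifies $N$ with $\cO_X(q(K_X+\Delta))$.

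Now insert $x^{\otimes e}$ into every factor $\cE$ of \eqref{eq:operation}. Under this identification, the resulting map is the Wronskian of \S\ref{sec:positivity}. Hence $w$ satisfies \eqref{eq:compatible}, and Corollary~\ref{cor:finite} applies.

\smallskip
\textit{Step 2.} We choose $m$ independently of $z$.

Fix $\lambda$ and a rational $\delta\in(0,1)$. For a given $m$, the condition on $(z,\sigma)$ in \eqref{eq:finite} is expressed by rank conditions on maps of vector bundles. By Chevalley's theorem, the points where \eqref{eq:finite} holds form a constructible subset $T_m\subset T$.

By Corollary~\ref{cor:finite}, these subsets cover $T$, and $T_m\subset T_{m'}$ when $m$ divides $m'$. A Noetherian scheme is quasi-compact in the constructible topology. Therefore $T_m=T$ for all sufficiently divisible $m$.

\smallskip
\textit{Step 3.} We estimate $\mu_m$ for a fixed $\lambda$ with $\|\lambda\|=1$.

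Take $m$ with $T_{m/2}=T$. The jumps of $w$ on $R_m$ have the following properties:
\begin{enumerate}
\item[(a)] all of them are at least $-m$;
\item[(b)] at least $h((1-\delta)m)$ of them are at least $-\delta m$;
\item[(c)] at least $h((1-\delta)m/2)$ of them are at least $m(\tau^+/2-\delta)$.
\end{enumerate}
Property (a) was noted in Step 1. Since $\tau\geq0$, property (b) follows from \eqref{eq:finite}, and so does (c) if $\tau^+=\tau$. Otherwise there is $y\in R_1$ with $w(y)=\tau^+$. Then (c) follows by considering $y^{m/2}\sigma R_{(1-\delta)m/2}$, where $\sigma$ is given by \eqref{eq:finite} in degree $m/2$.

Summing the jumps gives
\[
\mu_m(z,\lambda)\geq\frac{h((1-\delta)m/2)}{h(m)}\cdot\frac{\tau^+}{2}-\delta-\Bigl(1-\frac{h((1-\delta)m)}{h(m)}\Bigr).
\]
The right-hand side tends to $2^{-n-1}\tau^+$ if we let $m\to\infty$ and then $\delta\to0$. So for each $\varepsilon>0$ and all sufficiently divisible $m$,
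\begin{equation}\label{eq:estimate}
\mu_m(z,\lambda)\geq2^{-n-1}\tau^+-\varepsilon\qquad\text{for all }z.
\end{equation}

\smallskip
\textit{Step 4.} We choose $m$ independently of $\lambda$.

The continuous function $2\tau^+-\bar\lambda$ is positive for $\lambda\neq0$. This is clear if $\tau^+>0$, since $\bar\lambda\leq\tau^+$. If $\tau^+=0$, all weights on $E$ vanish. The weights on $W$ are then non-positive and not all zero, so $\bar\lambda<0$.

Choose $\varepsilon>0$ such that $2^{-n-2}(2\tau^+-\bar\lambda)\geq4\varepsilon$ on the unit sphere, and take a finite $\varepsilon$-net in this sphere. For sufficiently divisible $m$, \eqref{eq:estimate} shows that the left-hand side of \eqref{eq:HM} is at least $3\varepsilon$ on the net, for all $z$.

The function $\mu_m(z,\cdot)$ is a maximum of linear forms of norm at most one. So the left-hand side of \eqref{eq:HM} is $2$-Lipschitz in $\lambda$, and it is at least $\varepsilon$ on the whole sphere.
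\end{proof}

\begin{thm}\label{thm:open}
Let $S\to\fP$ be a family over a Noetherian scheme whose geometric fibers are valuatively klt. Then there is an open substack $\fU\subset\fP$ of finite type over $\bZ$ such that
\begin{enumerate}
\item $\fU$ contains every fiber for which $K_{X_s}+B_s$ is nef,
\item $\fU$ has finite diagonal, and
\item the coarse moduli space $U$ of $\fU$ is a quasi-projective scheme over $\bZ$.
\end{enumerate}
On each connected component, for suitable choices in Set-up~\ref{setup} and a suitable $m$, a power of $\Lambda_m$ descends to an ample line bundle.
\end{thm}

\begin{proof}
\textit{Step 1.} We define $\fU$.

The image of $S$ meets finitely many connected components of $\fP$, which can be treated separately. So we may assume that it lies in a connected open substack $\fP_0$ of finite type. Choose $H$ as in Set-up~\ref{setup}, then $t_0$ as in Lemma~\ref{lem:threshold}, and then $l$ such that $t\leq t_0$. Every fiber with $K_{X_s}+B_s$ nef lies in $\fP_1$.

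Apply Theorem~\ref{thm:stable} to the preimage of $\fP_1$ in $S$. Put $a=(n+1)q$ and $\nu=\nu(q)$. We may take $m>\nu(a+1)$, and so large that every member $X\subset\bP^{\rho-1}$ of $\fP_1$ is cut out by equations of degree $m$. Define
\[
\fU=\Phi_m^{-1}[\Gr_m^s/G].
\]
This open substack satisfies (1).

\smallskip
\textit{Step 2.} We prove (2).

Let $O$ be a complete discrete valuation ring with algebraically closed residue field and fraction field $K$. Let $X,X'$ be objects of $\fU(O)$ with an isomorphism over $K$. Choose framings over $O$. On the generic fiber they differ by some $g\in G(K)$, and $g\in G(O)$ by Lemma~\ref{lem:proper}.

The first component of $g$ is an automorphism of $\bP^{r-1}_O$ that carries $X_K$ to $X'_K$. By flatness it carries $X$ to $X'$. We identify these normal schemes.

The special fiber is a prime principal divisor, so the two polarizations agree. Neither $\varphi$ nor $\varphi'$ vanishes on the special fiber, so their zero divisors are the closures of the same divisor on $X_K$. Hence the isomorphism between $(\cK,\varphi)$ and $(\cK',\varphi')$ extends as well.

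By the valuative criterion, the diagonal of $\fU$ is proper. Its fibers are affine, so it is finite. By \cite{KM97}, $\fU$ has a coarse moduli space $U$, which is a separated algebraic space of finite type over $\bZ$.

\smallskip
\textit{Step 3.} We show that a geometric point of $\Gr_m$ comes from at most finitely many isomorphism classes $(X,B,L)$.

One summand of $C_m$ is $W^{\otimes m}$, and it maps to $R_m$ by multiplication. Its kernel determines $X\subset\bP^{\rho-1}$. This summand also identifies the given quotient of $C_m\otimes k$ with $H^0(X,\cO_X(m))$.

Another summand is
\[
(W^{\otimes a})^{\otimes\nu}\otimes E^{\otimes\nu}\otimes W^{\otimes(m-\nu(a+1))}.
\]
In the first factor insert $\nu$ forms of degree $a$ whose Wronskian $\Wr_q$ on $X$ is nonzero. By Lemma~\ref{lem:wronskian}, the monomials in $n+1$ general linear forms will do. In the last factor insert a power of a nonzero linear form. In the middle insert $x^{\otimes e\nu}$, where $x\in k^r$ is nonzero and has divisor $D_x\in|H|$.

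The resulting section of $\cO_X(m)$ has divisor
\[
Z+\nu(qB+eD_x),
\]
where $Z$ depends only on $X\subset\bP^{\rho-1}$ and on the chosen forms. So the point of $\Gr_m$ determines $qB+eD_x$ for every $x$. Since $|H|$ has no fixed part, it determines $B$ and $H$. Finally, $H$ has only finitely many roots of a given order in $\Pic(X)$.

\smallskip
\textit{Step 4.} We prove (3).

Let $\Gr_m^s\to Q$ be as in Theorem~\ref{thm:seshadri}. The morphism $\fU\to Q$ factors through $U$, and $U\to Q$ is quasi-finite by Step 3. It is also separated and of finite type. By Zariski's main theorem \cite[Theorem 7.2.10]{Ols16}, it is quasi-affine.

Therefore $U$ is a scheme, and ample line bundles on $Q$ pull back to ample line bundles on $U$. By Theorem~\ref{thm:seshadri}, one of them pulls back to a power of $\Lambda_m$ on $\fU$.
\end{proof}

\begin{thm}\label{thm:main'}
Let $\fM\subset\fP\otimes\Bbbk$ be as in Theorem~\ref{thm:main}. Then $\fM$ has finite diagonal, and its coarse moduli space is a quasi-projective scheme over $\Bbbk$.
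\end{thm}

\begin{proof}
Log resolutions exist in characteristic zero, and in dimension at most three in every characteristic \cite{CP}. By Proposition~\ref{prop:sing}, all geometric points of $\fM$ are valuatively klt.

Apply Theorem~\ref{thm:open} to an atlas of $\fM$ of finite type over $\Bbbk$. Then $\fM$ is a locally closed substack of $\fU\otimes\Bbbk$, so it has finite diagonal. By \cite{KM97}, it has a separated coarse moduli space $M$ of finite type over $\Bbbk$. The morphism $M\to U\otimes\Bbbk$ is injective on geometric points, hence quasi-affine. Thus $M$ is quasi-projective over $\Bbbk$.
\end{proof}

\begin{cor}\label{cor:jiang'}
If $\operatorname{char}k=0$, then $G_{klt}(d,u,\sigma)$ is a quasi-projective scheme over $k$.
\end{cor}

\begin{proof}
This space parametrizes $d$-dimensional klt projective varieties $X$ with $K_X$ semiample, together with a line bundle $A$ that is ample over the base of the Iitaka fibration, with numerical invariants $u$ and $\sigma$. By \cite[Theorem A.5]{Jia23}, it is the coarse moduli space of a separated Deligne--Mumford stack of finite type.

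On an atlas $S$ of finite type, choose $c$ such that $cK_{X/S}$ is Cartier. Then choose $a$ such that $L=\cO_X(acK_{X/S})\otimes A$ is relatively ample. The assignment $(X,A)\mapsto(X,0,L)$ defines a morphism from the stack to $\fP(d,c)\otimes k$ that is injective on geometric isomorphism classes.

By Proposition~\ref{prop:sing} and Theorem~\ref{thm:open}, it induces a separated quasi-finite morphism $G_{klt}(d,u,\sigma)\to U\otimes k$. This morphism is quasi-affine, and the corollary follows.
\end{proof}

\begin{rem}
Nefness cannot be omitted from Theorem~\ref{thm:main}, by \cite{Kol06}. Nor can klt be replaced by lc, since $(\bP^1,[0]+[\infty])$ has infinitely many automorphisms.

Two questions in positive characteristic are not settled here. First, boundedness is an assumption of Theorem~\ref{thm:main}, and we do not prove an analogue of \cite{Jia23}. Second, we do not know whether every klt pair of dimension at least four is valuatively klt. This would follow from the existence of log resolutions, and it is all that is needed to remove the second assumption of Theorem~\ref{thm:main}.
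\end{rem}

\end{document}
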